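\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\Cstar}{\ensuremath{C^*}}
\newcommand{\sa}{\mathrm{sa}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

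\title[Generators and nuclear dimension]{The generator problem for C*-algebras of finite nuclear dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a separable $C^*$-algebra of nuclear dimension $d<\infty$ is singly generated if and only if its largest $(\lfloor d/2\rfloor+1)$-subhomogeneous quotient is. A generic lift of any generator of this quotient is a generator, and the bound $\lfloor d/2\rfloor+1$ is optimal for every $d\geq1$. As a consequence, we compute the generator rank of every separable $C^*$-algebra of finite nuclear dimension.
\end{abstract}

\maketitle

\section{Introduction}

The generator problem asks when an operator algebra is generated by one element, that is, by a pair of self-adjoint elements. Its von Neumann algebraic form, from Kadison's list (see \cite{Ge}), has recently been answered affirmatively \cite{OAI1}. For \Cstar-algebras there are topological obstructions. The algebra $C(X)$ is singly generated only when $X$ is planar, and $C(X)\otimes M_k$ is not singly generated when $\dim X$ is large compared with $k$ \cite{Nagisa}. Any algebra with such a quotient inherits the obstruction.

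It is natural to ask whether finite-dimensional representations are the only source of trouble (compare \cite[Question~1.3]{TW} and \cite[Problem~XCVI]{STW}). Curda, Gonzales and Wu \cite{CGW} pointed out that no other obstruction was known, and proved that graph \Cstar-algebras, which have no problematic quotients, are singly generated. Elliott, Li and Niu \cite{ELN1} then found a simple AH algebra which is not singly generated. Their algebra has infinite nuclear dimension. We show that in finite nuclear dimension the question has a positive answer, whatever the ideal structure.

For $k\geq1$, let $I_k(A)$ be the intersection of the kernels of the irreducible representations of $A$ of dimension at most $k$. Thus $A/I_k(A)$ is the largest $k$-subhomogeneous quotient of $A$.

\begin{introthm}\label{thmA}
Let $A$ be a separable \Cstar-algebra of nuclear dimension at most $d<\infty$, and let $k=\lfloor d/2\rfloor+1$. Then $A$ is singly generated if and only if $A/I_k(A)$ is singly generated.
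\end{introthm}

For $d\geq1$ the value of $k$ cannot be lowered (Remark~\ref{rem:sharp}). Theorem~\ref{thmA} follows from a lifting theorem for any number of generators. Write $X_j(A)$ for the space of equivalence classes of $j$-dimensional irreducible representations, and put $\dim\emptyset=-1$. A property is \emph{generic} if it holds on a dense $G_\delta$ set.

\begin{introthm}\label{thmB}
Let $A$ be a separable \Cstar-algebra of finite nuclear dimension. Let $n\geq2$ and $k\geq1$ satisfy
\begin{equation}\label{eq:hyp}
\dim X_j(A)<2(n-1)(j-1)\qquad\text{for all }j>k.
\end{equation}
If a self-adjoint $n$-tuple generates $A/I_k(A)$, then a generic self-adjoint lift of it generates $A$.
\end{introthm}

Recall that Thiel's \emph{generator rank} $\gr(A)$ of a separable \Cstar-algebra is the least $n$ such that generating self-adjoint $(n+1)$-tuples are dense in its minimal unitization \cite{T21}.

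\begin{introcor}\label{corC}
Let $A$ be a separable \Cstar-algebra of nuclear dimension $d<\infty$, and write $X_j=X_j(A)$.
\begin{enumerate}[(i)]
\item If $d\leq1$, then $A$ is singly generated if and only if the weak$^*$ compact space of $*$-homomorphisms $A\to\C$ embeds in the plane.
\item If $A$ has no irreducible representation of dimension at most $\lfloor d/2\rfloor+1$, then a generic element of $A$ is a generator.
\item If $A$ is not commutative, then
\[
\gr(A)=\max\Big\{1,\ \dim(X_1\times X_1),\ \sup_{j\geq2}\Big\lceil\frac{\dim X_j+1}{2j-2}\Big\rceil\Big\}.
\]
\end{enumerate}
\end{introcor}

We briefly compare these statements with earlier work. The closest result is due to Thiel \cite{T23}, who proved the formula in (iii) for subhomogeneous algebras. We use his theorem to deal with representations of bounded dimension. Unital separable $\cZ$-stable algebras are singly generated \cite{TW}, and their generators are generic if they have real rank zero or are approximately subhomogeneous \cite{T22,T23}. By \cite{OAI2}, a separable algebra of finite nuclear dimension with no elementary subquotients is $\cZ$-stable, so \cite{TW} applies to the unital ones. Single generation has also been obtained without nuclearity, under comparison hypotheses \cite{BCC,ELN2,Ma}. In particular, \cite{ELN2} covers separable unital algebras with a trace which have strict comparison by tracial states and contain $\cZ$ unitally.

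The main new feature here is that type~I, stably finite and purely infinite subquotients may occur together and be glued in any way. Such an algebra cannot be treated one subquotient at a time, because single generation does not pass to extensions. For graph algebras this difficulty was overcome in \cite{CGW} by an explicit construction. Graph algebras have nuclear dimension at most two \cite{EFS}, and Theorem~\ref{thmB} contains that result (Remark~\ref{rem:graph}). It also gives the exact number of generators of the \Cstar-algebra of a finitely generated nilpotent group (Remark~\ref{rem:nil}). None of the recent preprints just mentioned is used in the proofs of the three results above.

Here is the idea of the proof. In a matrix algebra, any self-adjoint pair $(a,b)$ can be perturbed to a generating pair by making the eigenvalues simple and putting the two eigenbases in general position. An algebra of finite nuclear dimension is covered by boundedly many pieces which resemble sums of matrix algebras. These pieces overlap, and a perturbation made on one of them destroys the matrix structure of the others. We therefore give each piece its own interval in the spectrum of $a$, and perturb only inside the corresponding spectral subspace. Using the spectrum of one generator to label blocks of the other is an old device; see \cite{OZ,TW,CGW}.

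The cost is that each piece now gives information about one spectral subspace only. Our main technical result, Proposition~\ref{prop:cyclic}, implies that for a generic pair these subspaces are cyclic for $\Cstar(1,a,b)$, so that the information spreads to a whole ideal. Its proof borrows two classical ideas. One is the use of compressed resolvents in the Aronszajn--Donoghue theory of finite-rank perturbations. The other is the invariance of the controllable subspace under feedback in linear control theory. Baire category arguments for generation were used before in \cite{T21,OAI1,ELN2}.

Section~\ref{sec:prelim} collects background material. In Section~\ref{sec:models} we extract finite-dimensional models from nuclear dimension, and in Section~\ref{sec:cyclic} we prove the cyclicity result. Section~\ref{sec:proof} puts the two together.

\section{Preliminaries and basic facts}\label{sec:prelim}

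A completely positive contractive (c.p.c.) map is \emph{order zero} if it preserves orthogonality of positive elements. All our order zero maps are c.p.c.\ and have unital domain. Such a map has the form $\varphi=\varphi(1)\pi(\cdot)$, where $\pi$ is a $*$-homomorphism into the bidual of the codomain whose range commutes with $\varphi(1)$. For continuous $\gamma\colon[0,1]\to[0,1]$ with $\gamma(0)=0$, the map $\gamma(\varphi)=\gamma(\varphi(1))\pi(\cdot)$ is order zero with the same codomain \cite{WZ09}. The \emph{top} of $\varphi$ is the $*$-homomorphism $\rho=1_{\{1\}}(\varphi(1))\pi(\cdot)$. Note that $\rho(P)=1_{\{1\}}(\varphi(P))$ for projections $P$.

A \Cstar-algebra $A$ has \emph{nuclear dimension} at most $d$ if its identity map is a point-norm limit of maps $\sum_{i=0}^d\varphi^{(i)}\theta^{(i)}$, where $\theta^{(i)}$ is a c.p.c.\ map into a finite-dimensional \Cstar-algebra $F^{(i)}$ and $\varphi^{(i)}\colon F^{(i)}\to A$ is order zero \cite{WZ10}. We use the following results.

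\begin{enumerate}[(F1)]
\item Nuclear dimension does not increase on passing to ideals, quotients or unitizations. For a separable homogeneous algebra it is the covering dimension of the spectrum \cite[Section~2]{WZ10}. Hence $\dim X_j(A)\leq d$ for all $j$.
\item For unital $A$ one can arrange that $\theta^{(i)}(x)\theta^{(i)}(y)-\theta^{(i)}(1)\theta^{(i)}(xy)\to0$ for all $x,y\in A$ \cite[Proposition~3.2]{WZ10}.
\item If $A$ has nuclear dimension at most $d$, and $x,y_0,\dots,y_d$ in its Cuntz semigroup satisfy $(m+1)x\leq my_i$ for some $m$ and all $i$, then $x\leq y_0+\dots+y_d$ \cite{Robert}.
\item Let $F_\infty=\prod F_n/\bigoplus F_n$ with each $F_n$ finite-dimensional. Two commuting self-adjoint elements of $F_\infty$ lift to commuting self-adjoint elements of $\prod F_n$. This is Lin's theorem \cite{Lin}.
\item If $A$ is separable, subhomogeneous and nonzero, then $\gr(A)$ is given by the formula in Corollary~\ref{corC}(iii) with the entry $1$ omitted \cite{T23}.
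\item A \Cstar-subalgebra $B$ of a liminal algebra $A$ equals $A$ if irreducible representations of $A$ restrict to nonzero irreducible representations of $B$, and inequivalent ones stay inequivalent \cite[Section~11.1]{Dix}.
\end{enumerate}

\begin{notation}
Until Subsection~\ref{sub:end}, $A$ is a unital separable \Cstar-algebra of nuclear dimension at most $d$, $I$ is a closed ideal of $A$, and $N=d+1$. We regard $A\subseteq A^{**}\subseteq B(\HH)$ via the universal representation. For a \Cstar-algebra $D$ put $D_\infty=\ell^\infty(D)/c_0(D)$, so that $A\subseteq A_\infty\subseteq B(\HH)_\infty$. A \emph{cutoff} is a continuous function with values in $[0,1]$.
\end{notation}

\subsection{Semicontinuity}
Let $a\in A_\sa$, let $\Lambda\subseteq\R$ be closed, and let $x$ be an element of $A$ or a row over $A$. If cutoffs $f_n$ decrease pointwise to $1_\Lambda$, then Dini's argument on the state space gives
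\begin{equation}\label{eq:dini}
\norm{1_\Lambda(a)x}=\inf_n\norm{f_n(a)x}.
\end{equation}
So an inequality $\norm{1_\Lambda(a)x}<\delta$ survives small perturbations of $a$ and $x$, and also survives replacing $\Lambda$ by a small neighbourhood.

Let $\Omega$ be a complete metric space. Given a family of continuous maps $\Omega\to A$, let $R(\omega)$ be the closed span of their values at $\omega$. Each function $\omega\mapsto\dist(x,R(\omega))$ is upper semicontinuous, and hence continuous at a generic point. Since $A$ is separable, a generic $\omega$ is a \emph{continuity point} of $R$, meaning that all these functions are continuous at $\omega$. To prove that $x\in R(\omega)$ at a continuity point, it is enough to find $\omega_n\to\omega$ with $\dist(x,R(\omega_n))\to0$.

\subsection{Three elementary lemmas}

\begin{lemma}\label{lem:interp}
Let $e\in I$ be a positive contraction, $p=1_{\{1\}}(e)$, $\Delta\in A_\sa$ and $\eta>0$. There is $z\in I_\sa$ with $zp=\Delta p$ and $\norm z\leq3\norm{\Delta p}+\eta$.
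\end{lemma}

\begin{proof}
Take $z=\Delta e^m+e^m\Delta-e^m\Delta e^m$ for large $m$, and use \eqref{eq:dini}.
\end{proof}

\begin{lemma}\label{lem:move}
Let $\varphi_n\colon F_n\to A$ be order zero maps with tops $\rho_n$, and let $g_n\in A$ be positive contractions with $\norm{(1-g_n)\rho_n(1)}\to0$. There are order zero maps $\varphi_n'\colon F_n\to\overline{g_nAg_n}$ whose tops satisfy $\norm{\rho_n'-\rho_n}\to0$. If $\varphi_n$ takes values in $I$, so does $\varphi'_n$.
\end{lemma}

\begin{proof}
Fix a large $n$, drop it from the notation, and let $\norm{(1-g)\rho(1)}<\delta<1$. Replace $\varphi$ by $\gamma(\varphi)$, where $\gamma$ is supported close to $1$ and $\gamma^{-1}(1)=\{1\}$. This does not change the top. By \eqref{eq:dini} we may thus assume that $t=\varphi(1)$ satisfies $ct=t$ for a positive contraction $c$ with $\norm{(1-g)c}<\delta$.

Put $w=gt=(1-(1-g)c)t$. The first factor is invertible, so $w^*w$ and $t$ generate the same hereditary subalgebra. If $w=V|w|$ is the polar decomposition, then $\varphi'=V\varphi(\cdot)V^*$ is an order zero map into $\overline{wAw^*}$ with top $V\rho(\cdot)V^*$. Finally $\norm{w-t}\leq\delta$, so $\norm{|w|-t}\leq\sqrt{2\delta}$. As $t\rho(1)=\rho(1)$, we get $\norm{V\rho(1)-\rho(1)}\leq\delta+\sqrt{2\delta}$.
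\end{proof}

\begin{defin}
Let $a\in A_\sa$, let $U$ be an open interval, and let $e\in I$ be a positive contraction. An \emph{$L$-frame in $U$ over $e$} is a row $v=(v_1,\dots,v_L)$ of contractions in $I$ such that $v_l^*v_j=0$ for $l\neq j$, $v_l^*v_le=e$ for all $l$, and $f(a)v=v$ for some cutoff $f\in C_c(U)$.
\end{defin}

The next statement is a form of Glimm's lemma.

\begin{lemma}\label{lem:frame}
Let $\pi$ be an irreducible representation of $A$ with $\pi(I)\neq0$. If $1_U(\pi(a))$ has rank at least $L$, there is an $L$-frame in $U$ over some $e$ with $\norm{\pi(e)}=1$.
\end{lemma}

\begin{proof}
Choose a cutoff $f_0\in C_c(U)$ such that $f_0(\pi(a))$ has rank at least $L$. Then $\pi$ induces an irreducible representation of $D=\overline{f_0(a)If_0(a)}$ of dimension at least $L$. By Kadison transitivity and projectivity of the cone over $M_L$ \cite{Loring}, there is an order zero map $\varphi\colon M_L\to D$ with $\norm{\pi\varphi(1)}=1$. Put $v_l=\gamma(\varphi)(e_{l1})$, where $\gamma(s)=\min\{2s,1\}$, and $e=2(\varphi(e_{11})-\frac12)_+$.
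\end{proof}

\section{Finite-dimensional models}\label{sec:models}

We begin with a standard reformulation of nuclear dimension.

\begin{lemma}\label{lem:colours}
Every positive contraction $w\in A_\infty\cap A'$ is a sum of positive elements $c_0,\dots,c_d\in A_\infty\cap A'$ commuting with $w$, such that each $c=c_i$ has the following property. There are finite-dimensional algebras $F_n$, order zero maps $\varphi_n\colon F_n\to A$ inducing $\varphi\colon F_\infty\to A_\infty$, and an order zero map $\psi\colon A\to F_\infty$, with
\[
\varphi\psi(x)=cx\qquad(x\in A).
\]
\end{lemma}

\begin{proof}
Let $S=\Cstar(A,w)$, and fix representatives of a dense sequence in $S$. For each $n$, choose an approximation as in (F2) which is good to within $1/n$ on the $n$-th terms of the first $n$ representatives. This gives order zero maps $\theta^{(i)}\colon S\to F^{(i)}_\infty$ such that $\sum_i\varphi^{(i)}\theta^{(i)}$ is the inclusion of $S$. Each summand is a completely positive map dominated by a $*$-homomorphism. By Arveson's Radon--Nikodym theorem it is multiplication by $\varphi^{(i)}\theta^{(i)}(1)$, and this element commutes with $S$. Put $\psi^{(i)}(x)=\theta^{(i)}(wx)$ and $c_i=\varphi^{(i)}\theta^{(i)}(w)$.
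\end{proof}

\begin{defin}
A \emph{model} consists of order zero maps $\varphi_n\colon F_n\to I$, with $F_n$ finite-dimensional, and an order zero map $\psi\colon A\to F_\infty$, such that the $*$-homomorphism $\rho\colon F_\infty\to B(\HH)_\infty$ induced by the tops of the $\varphi_n$ satisfies
\begin{equation}\label{eq:model}
\rho(\psi(x))=x\rho(\psi(1))\qquad(x\in A).
\end{equation}
The model \emph{covers} a positive element $h\in A_\infty\cap A'$ if $\rho(\psi(1))h=h$.
\end{defin}

Multiplying \eqref{eq:model} on the right by powers of $\rho(\psi(1))$ shows that it also holds for each map $\gamma(\psi)$.

Let $u\in I_\infty\cap A'$ be represented by a quasicentral approximate unit of $I$. Then $ux=x=xu$ for $x\in I$.

\begin{prop}\label{prop:pairs}
For every $\eps>0$ there are $N(N+1)$ pairs $(g_r,h_r)$ such that $g_r$ and $h_r$ are covered by a common model for each $r$, and
\[
\Big\lVert uTu-\sum_rg_rTh_r\Big\rVert\leq\eps\norm T\qquad(T\in B(\HH)_\infty).
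\]
\end{prop}

\begin{proof}
For $0<s<1$, let $\gamma_s$ be $0$ on $[0,s/2]$, $1$ on $[s,1]$, and linear in between. Suppose that $c\in I_\infty$ has the property in Lemma~\ref{lem:colours}. We first build a model which covers $f(c)$ for every cutoff $f$ vanishing on $[0,s]$.

Write $\varphi_n=t_n\pi_n(\cdot)$, and lift $\psi(1)$ to positive contractions $H_n$. Then $c$ is represented by the commuting products $t_n\pi_n(H_n)$. Restrict $\gamma_s(\varphi_n)$ to the corner of $F_n$ given by $1_{[s/2,1]}(H_n)$, and replace $\psi$ by $\gamma_s(\psi)$. The new tops are restrictions of $1_{[s,1]}(t_n)\pi_n(\cdot)$. Multiplying $\varphi\psi(x)=x\varphi\psi(1)$ on the right by $(t_n^{-1}1_{[s,1]}(t_n))_n$, and then passing to $\gamma_s(\psi)$, gives \eqref{eq:model}. Functional calculus in $t_n$ and $\pi_n(H_n)$ gives the covering property and the identity $\gamma_{s^2/2}(c)\rho(1)=\rho(1)$. By Lemma~\ref{lem:move} we may, without changing $\rho$, move the maps into the hereditary subalgebras generated by any chosen positive contractive lifts of $\gamma_{s^2/2}(c)$ in $I$. We call the result an $s$-model for $c$.

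Now use Lemma~\ref{lem:colours} to write $u=\sum_ic_i$, and then
\[
u\big(1-\gamma_{s^2/4}(c_i)\big)=\sum_jc_{ij}.
\]
Put $h_i=(c_i-s)_+$. An $(s^2/8)$-model for $c_i$ covers both members of the pair $(\gamma_{s^2/4}(c_i)u,\,h_i)$. The elements $\gamma_{s^2/2}(c_i)$ and $\gamma_{s^2/2}(c_{ij})$ are orthogonal, so they have orthogonal lifts. The direct sum of the corresponding $s$-models is then a model, and it covers both members of $((c_{ij}-s)_+,\,h_i)$. For these $N+N^2$ pairs the norm in the statement is at most $(N+N^2)s\norm T$.
\end{proof}

The following lemma is our general position principle.

\begin{lemma}\label{lem:gp}
Let $g\in A$ be a positive contraction, $k_0,\dots,k_d\in A_\sa$ and $\eps>0$. There are self-adjoint $z_0,\dots,z_d\in gAg$ of norm at most $\eps$ such that
\[
\sum_{l=0}^d\norm{g(k_l+z_l)\xi}^2\geq\frac{\eps^2}{4N}\norm\xi^2
\qquad\text{whenever }\xi\in\HH,\ g\xi=\xi.
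\]
\end{lemma}

\begin{proof}
Let $p=1_{\{1\}}(g)$ and $x_l=gk_lg+M(1-g)$, where $M>0$ is large. Apply Lemma~\ref{lem:colours} to $w=1$, and let $\varphi,\psi$ be the maps belonging to $c_l$. By (F4) there is a self-adjoint unitary $\sigma\in F_\infty$ which commutes with $\psi(1)$ and $\psi(x_l)$ and satisfies $\sigma\psi(x_l)=|\psi(x_l)|$. The self-adjoint contraction $s_l=\varphi(\sigma\psi(1))$ satisfies
\[
s_l^2=c_l^2,\qquad s_lx_l=\varphi(|\psi(x_l)|)\geq0.
\]
In particular $s_l$ commutes with $x_l$, and
\[
\sum_l(x_l+\eps s_l)^2\geq\eps^2\sum_lc_l^2\geq\eps^2/N.
\]
Since $x_lp=gk_lp$, we have $M(1-g)s_lp=s_lgk_lp-gk_lgs_lp$. Therefore
\[
\norm{(x_l+\eps s_l)p-g(k_l+\eps gs_lg)p}=\eps\norm{(1-g^2)s_lp}\leq4\eps\norm{k_l}/M.
\]
For large $M$ this gives $\sum_l|g(k_l+\eps gs_lg)p|^2\geq\eps^2p/(2N)$. Lift $s_l$ to self-adjoint contractions $s_{l,n}$, and take $z_l=\eps gs_{l,n}g$ for a large $n$.
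\end{proof}

\section{Cyclic rows}\label{sec:cyclic}

In this section we show that a self-adjoint element and a sufficiently long row can be perturbed so that the row becomes approximately cyclic. The required length depends only on $d$.

\begin{notation}
Fix a positive contraction $e\in I$. Put $e_t=(e-t)_+$, $C=\overline{eAe}$ and $C_t=\overline{e_tAe_t}$. A column $\zeta$ over $C$ is \emph{$t$-isometric} if $\norm\zeta\leq1$ and $\zeta^*\zeta e_t=e_t$. For $a\in A_\sa$ and a row $y$ over $A$, let $\KK(a,y)$ be the closed span of the elements $f(a)y\eta$, where $f$ is continuous and $\eta$ is a column over $\overline{eA}$. A \emph{feedback} for $y$ is a perturbation $a\mapsto a+yzy^*$, where $z$ is a self-adjoint matrix over $C$. Its \emph{size} is $\norm z$. Finally, set
\[
L_0=N^2(2N+1),\qquad L=L_0^3.
\]
\end{notation}

The first lemma says that, after a small feedback, any $L_0$ elements are approximately linearly dependent on a given eigenspace of $a$.

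\begin{lemma}\label{lem:room}
Let $a\in A_\sa$, let $y$ be a row of length $L_0$ over $A$, and let $\lambda\in\R$, $0<s<t<1$ and $\delta>0$. There are a feedback $a'$ for $y$ of size less than $\delta$ and a $t$-isometric column $\zeta$ over $C_s$ such that $\norm{1_{\{\lambda\}}(a')y\zeta}<\delta$.
\end{lemma}

\begin{proof}
We may assume that $\lambda=0$. Choose positive contractions $q,g,g^+\in\Cstar(e_s)$ with $qe_t=e_t$, $gq=q$ and $g^+g=g$. Write $[x]$ for the Cuntz class of $x^*x$, so that $[x+x']\leq[x]+[x']$ and $[x'xx'']\leq[x]$.

\smallskip\noindent\emph{Claim.} Let $y$ be a row of length $N$ and let $\delta'>0$. There are a feedback $a'$ for $y$ of arbitrarily small size, and positive elements $r,p\in M_N(C_s)$, such that
\[
pr=r,\qquad[q]\leq2N[r],\qquad\norm{1_{\{0\}}(a')yp}<\delta'.
\]

Fix a small $\eps<\frac12$ and put $\sigma=\eps/(4N)$. Choose $\tau>0$ with $2\sqrt\tau/\sigma<\delta'$. Let $\tilde y=yg^+$ and
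\[
G=\tilde y^*(a-i\tau)^{-1}\tilde y\in M_N(A).
\]
Since $\im G=\tau\tilde y^*(a^2+\tau^2)^{-1}\tilde y\geq0$, the inverse $K=(G+i)^{-1}$ exists and is a contraction. The identity $K(\im G+1)K^*=-\im K$ gives
\begin{equation}\label{eq:res}
\norm{K\tilde y^*(a-i\tau)^{-1}}^2=\tau^{-1}\norm{K(\im G)K^*}\leq\tau^{-1}.
\end{equation}
Apply Lemma~\ref{lem:gp} to $g$, $\eps$ and the elements $\re K_{ll}$, and call the resulting elements $\tilde z_l$. By functional calculus there are self-adjoint $z_l\in\overline{gAg}$ of norm at most $2\eps$ with $z_l(1+z_l^2)^{-1}=\tilde z_l$. Let $z$ be the diagonal matrix with entries $z_l$, and put
\[
a'=a+yzy^*=a+\tilde yz\tilde y^*,\qquad P=1_{\{0\}}(a').
\]
Multiplying $a'P=0$ on the left by $\tilde y^*(a-i\tau)^{-1}$ yields
\[
(1+Gz)\tilde y^*P=-i\tau\,\tilde y^*(a-i\tau)^{-1}P.
\]
Hence, by \eqref{eq:res}, the matrix
\[
W=K(1+Gz)g^+=\big(K(1-iz)+z\big)g^+
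\]
satisfies $\norm{Wy^*P}\leq\sqrt\tau$. Put $r=(|W|-\sigma)_+$ and $p=\gamma(|W|)$, where the cutoff $\gamma$ is $0$ on $[0,\sigma/2]$ and $1$ on $[\sigma,\infty)$. Then $pr=r$ and $\norm{Pyp}\leq2\sqrt\tau/\sigma<\delta'$.

It remains to bound $[r]$ from below. As $g^+$ acts as a unit on $(1-iz)^{-1}g$, we have
\[
gW(1-iz)^{-1}g=g\big(K+z(1-iz)^{-1}\big)g.
\]
The $l$-th diagonal entry of this matrix has real part $g(\re K_{ll}+\tilde z_l)g$. Polar decomposition gives $W_0\in M_N(A)$ with $|W_0|=r$ and $\norm{W-W_0}\leq\sigma$. Let $m_l$ be the real part of the $l$-th diagonal entry of $gW_0(1-iz)^{-1}g$, so that $[m_l]\leq2[r]$. If $g\xi=\xi$, then
\[
\Big(\sum_l\norm{m_l\xi}^2\Big)^{1/2}\geq\Big(\frac{\eps}{2\sqrt N}-\sigma\sqrt N\Big)\norm\xi=\frac{\eps}{4\sqrt N}\norm\xi.
\]
So $q(\sum_lm_l^2)q$ dominates a positive multiple of $q^2$, and $[q]\leq2N[r]$. This proves the claim.

\smallskip
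Now split the given row into $M=N(2N+1)$ blocks $y_j$ of length $N$, and apply the claim to each in turn with $\delta'=\delta/M$. By \eqref{eq:dini}, each feedback can be taken small enough to preserve the earlier inequalities. We obtain a single small feedback $a'$ and elements $r_j,p_j$. For any set $S$ of $2N+1$ indices we have $(2N+1)[q]\leq2N\sum_{j\in S}[r_j]$. There are $N$ disjoint such sets, so (F3) gives $[q]\leq[r]$ for $r=\bigoplus_jr_j$. Hence there is a column $\zeta\in r^{1/2}A^{L_0}$ with $\zeta^*\zeta=2(q-\frac12)_+$. This column is $t$-isometric, has entries in $C_s$, and is fixed by $\bigoplus_jp_j$. The required estimate follows.
\end{proof}

Lemma~\ref{lem:room} can be iterated. Suppose that $y$ is split into blocks, that an $s$-isometric column is given for each block, and that $Z$ is the block diagonal matrix of these columns. A feedback for $yZ$ is then a feedback for $y$ of no greater size. Moreover, if $\zeta'$ is a $t$-isometric column over $C_s$, then $Z^*Z\zeta'=\zeta'$, so $Z\zeta'$ is $t$-isometric.

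\begin{lemma}\label{lem:room2}
For rows of length $L_0^2$, Lemma~\ref{lem:room} holds with $\{\lambda\}$ replaced by any two-point set $\{\lambda,\lambda'\}$.
\end{lemma}

\begin{proof}
Choose $s<s'<t$. Apply Lemma~\ref{lem:room} at $\lambda$, with parameters $(s,s')$, to each of $L_0$ blocks, and form $Z$ as above. Then apply it to $yZ$ at $\lambda'$ with parameters $(s',t)$. Take each feedback small enough to preserve the earlier estimates.
\end{proof}

\begin{prop}\label{prop:cyclic}
Let $a\in A_\sa$, let $y$ be a row of length $L$ over $I$, and let $x\in\overline{Ae}$. There are $a_n\in a+I_\sa$ and rows $y_n$ over $I$ such that $a_n\to a$, $y_n\to y$ and $\dist(x,\KK(a_n,y_n))\to0$.
\end{prop}

\begin{proof}
We may assume that $x\in\overline{Ae_t}$ for some $0<t<1$. Fix $0<\eps<\frac12$. We perturb $(a,y)$ three times, each time by at most $\eps$, so that in the end $\dist(x,\KK(a,y))<4\eps$. Choose points $\lambda_0<\dots<\lambda_M$ with gaps less than $\eps$, where $\lambda_0<-\norm a-1$ and $\lambda_M>\norm a+1$. Put $\Lambda_j=\{\lambda_{j-1},\lambda_j\}$.

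\smallskip\noindent\emph{Step 1: the division points.}
Let $q_0\in\Cstar(e_{t/2})$ be a positive contraction with $xq_0=x$. Fix $j$ and a small $\theta>0$. By Lemma~\ref{lem:room2}, applied to the first $L_0^2$ entries of $y$, after a small feedback there is a $t$-isometric $\zeta$ with $\norm{1_{\Lambda_j}(a)y\zeta}<\theta\eps/M$. Put $\xi_j=\theta^{-1}\zeta q_0$. Then
\[
(y+\theta x\zeta^*)\xi_j=x+\theta^{-1}y\zeta q_0.
\]
Replace $y$ by $y+\theta x\zeta^*$. Do this for $j=1,\dots,M$ in turn, with perturbations small enough to preserve the earlier estimates. At the end, the elements $r_j=x-y\xi_j\in\overline{Ae_{t/2}}$ satisfy
\[
\norm{1_{\Lambda_j}(a)r_j}<\eps/M\qquad(j=1,\dots,M).
\]

\smallskip\noindent\emph{Step 2: reduction to eigenvectors.}
Choose $\sigma>0$, smaller than a quarter of every gap, such that the last inequalities hold for the closed $2\sigma$-neighbourhoods of the $\Lambda_j$. Let $\Delta_j=[\lambda_{j-1}+\sigma,\lambda_j-\sigma]$, with midpoint $\mu_j$. Take cutoffs $G_j$ which sum to $1$ on the spectrum of $a$, with $G_j=1$ on $\Delta_j$ and $G_j=0$ outside $(\lambda_{j-1}-\sigma,\lambda_j+\sigma)$. Take cutoffs $\chi_j$ supported in $\Delta_j$ and equal to $1$ on $[\lambda_{j-1}+2\sigma,\lambda_j-2\sigma]$. Put
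\[
x_0=\sum_jG_j(a)y\xi_j\in\KK(a,y),\qquad w_j=\chi_j(a)r_j.
\]
Then $x-x_0-\sum_jw_j=\sum_j(G_j-\chi_j)(a)r_j$ has norm less than $\eps$.

Functional calculus in $w_jw_j^*$ gives $x_j\in\overline{Ae_{t/2}}$ with $\norm{x_j-w_j}<\eps/M$, and positive contractions $u_j\in I$ with $u_jx_j=x_j$ and $u_j\leq1_{\Delta_j}(a)$. Replace $a$ by
\[
a+\sum_j\big((1-u_j)(a-\mu_j)(1-u_j)-(a-\mu_j)\big).
\]
The $j$-th summand lies in $I$, has norm at most $\eps$, and is supported on the reducing subspace $1_{\Delta_j}(a)\HH$. On that subspace the new element still has spectrum in $\Delta_j$. So the elements $G_j(a)$ are unchanged, and $x_0\in\KK(a,y)$ still holds. With $X=x_1+\dots+x_M$ we now have
\[
\norm{x-x_0-X}<2\eps,\qquad ax_j=\mu_jx_j\quad(j=1,\dots,M).
\]
By upper semicontinuity of $\dist(x_0,\KK(\cdot,\cdot))$, it remains to find $(a',y')$ arbitrarily close to $(a,y)$ with $\dist(X,\KK(a',y'))<\eps$.

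\smallskip\noindent\emph{Step 3: the eigenvectors.}
Let $a'=a+yzy^*$ be any feedback of size at most $1$. Then $(a'-\mu_i)x_i=y\eta_i$, where $\eta_i=zy^*x_i$ is a column over $\overline{eA}$ of norm at most $\norm y\norm{x_i}$. So if $h$ is continuous and vanishes near every $\mu_i$, then
\begin{equation}\label{eq:feedback}
h(a')X=\sum_{i=1}^Mh_i(a')y\eta_i,\qquad\text{where }h_i(\lambda)=\frac{h(\lambda)}{\lambda-\mu_i}.
\end{equation}
We now choose $a'$ by successive arbitrarily small feedbacks, each preserving the earlier estimates.

Fix a small $\theta>0$ and put $s=t/4$. Split $y$ into $L_0^2$ blocks of length $L_0$, and apply Lemma~\ref{lem:room} to each block at each $\mu_j$. This gives block diagonal matrices $Z_j$ of $(s/2)$-isometric columns with $\norm{1_{\{\mu_j\}}(a')yZ_j}<\theta$. Choose disjoint closed intervals $W_j$, with $\mu_j$ in the interior of $W_j$, such that $\norm{1_{W_j}(a')yZ_j}<\theta$. Let $2\kappa$ be the distance from $\bigcup_j\partial W_j$ to $\{\mu_1,\dots,\mu_M\}$. Choose $\delta>0$ with
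\[
M\kappa^{-1}\delta\norm y\sum_{i=1}^M\norm{x_i}<\eps.
\]
Next apply Lemma~\ref{lem:room2} to each row $yZ_j$ at $\partial W_j$, with parameters $(s/2,s)$. This fixes $a'$, and gives $s$-isometric columns $\zeta_j$ and open neighbourhoods $O_j$ of $\partial W_j$ with
\[
\norm{1_{W_j}(a')y\zeta_j}<\theta,\qquad\norm{1_{O_j}(a')y\zeta_j}<\delta.
\]
Shrink the $O_j$ so that they have distance at least $\kappa$ from every $\mu_i$ and the sets $W_j\cup O_j$ are disjoint.

Let $f_j$ be a cutoff supported in $W_j$ and equal to $1$ on an open set $W_j'\supseteq W_j\setminus O_j$. Let $q\in\Cstar(e_s)$ be a positive contraction with $Xq=X$, and note that $q\zeta_j^*\zeta_j=q$. Define
\[
y'=y+\sum_jf_j(a')(\theta X-y\zeta_j)q\zeta_j^*.
\]
Then $\norm{y'-y}\leq M\theta(\norm X+1)$, which is as small as we wish. Take a partition of unity subordinate to the cover of $\R$ by $\R\setminus\bigcup_jW_j$, the sets $W'_j$ and the sets $O_j$. Let $h$ be one of its $2M+1$ members.

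If $h$ is supported outside $\bigcup_jW_j$, then $h_i(a')y'=h_i(a')y$. So $h(a')X\in\KK(a',y')$ by \eqref{eq:feedback}.

If $h$ is supported in $W'_j$, then
\[
h(a')y'\zeta_jq^m=\theta h(a')X+h(a')y\zeta_j(1-q)q^m\longrightarrow\theta h(a')X
\]
as $m\to\infty$. Again $h(a')X\in\KK(a',y')$.

If $h$ is supported in $O_j$, put $\eta_i'=(1-\zeta_j\zeta_j^*)\eta_i$. Then $q\zeta_j^*\eta_i'=0$, so $h_i(a')y'\eta_i'=h_i(a')y\eta_i'$. By \eqref{eq:feedback},
\[
\Big\lVert h(a')X-\sum_ih_i(a')y'\eta'_i\Big\rVert
=\Big\lVert\sum_ih_i(a')y\zeta_j\zeta_j^*\eta_i\Big\rVert
\leq\kappa^{-1}\delta\sum_i\norm{\eta_i}<\frac\eps M.
\]
Summing over the partition of unity gives $\dist(X,\KK(a',y'))<\eps$.
\end{proof}

\section{The proof}\label{sec:proof}

Fix $a_0,b_0\in A_\sa$, and consider the complete metric space
\[
\Omega=(a_0+I_\sa)\times(b_0+I_\sa).
\]
Subsection~\ref{sub:generic} shows that a generic pair in $\Omega$ has many spectral subspaces and that they are cyclic. Subsection~\ref{sub:comm} places a model in each of them. Subsection~\ref{sub:large} combines the two to capture all representations of large dimension, and Subsection~\ref{sub:end} deals with the remaining ones.

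\subsection{Spectral subspaces of a generic pair}\label{sub:generic}

For an open interval $U$ and $(a,b)\in\Omega$, define the right ideal
\[
R_U(a,b)=\overline{\operatorname{span}}\,\{wf(a)x: w\in\Cstar(1,a,b),\ f\in C_0(U),\ x\in A\}.
\]
Let $J_U(a)$ be the closed ideal generated by the elements $f(a)xf'(a)$, where $x\in A$ and $f,f'\in C_0(U)$ satisfy $ff'=0$. An irreducible representation $\pi$ annihilates $J_U(a)$ exactly when $U$ contains at most one point of the spectrum of $\pi(a)$.

Call $(a,b)\in\Omega$ \emph{regular} if it is a continuity point of $\Cstar(1,\cdot,\cdot)$, and of $R_U$ and $J_U$ for every bounded open interval $U$ with rational endpoints. A generic pair is regular.

\begin{lemma}\label{lem:spectrum}
Let $(a,b)$ be regular, and let $\pi$ be an irreducible representation of $A$ with $\pi(I)\neq0$. Every isolated point of the spectrum of $\pi(a)$ has multiplicity at most $N$.
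\end{lemma}

\begin{proof}
Suppose that a rational interval $U$ contains exactly one point of the spectrum, and that its multiplicity exceeds $N$. Then $\pi(J_U(a))=0$. Lemma~\ref{lem:frame} gives a frame $(w,v_0,\dots,v_d)$ in $U$ over some $e$ with $\norm{\pi(e)}=1$. Put $q=(e-\frac12)_+$, and choose a positive contraction $g\in\Cstar(e)$ with $gq=q$. Apply Lemma~\ref{lem:gp} to $k_l=\re(w^*av_l)$ with a small $\eps$, and set
\[
a'=a+\sum_l(wz_lv_l^*+v_lz_lw^*).
\]
Then $w^*a'v_l=w^*av_l+z_l$.

The frame, and hence the perturbation, is supported on the spectral subspace of $a$ for a compact subinterval of $U$. For small $\eps$ there is therefore $f\in C_c(U)$ with $f(a')v_l=v_l$ for all $l$. In an irreducible representation annihilating $J_U(a')$, the element $a'v_l$ thus becomes a scalar multiple of $v_l$, and $w^*a'v_l$ vanishes. So $w^*a'v_l\in J_U(a')$, and hence $m_l=g(k_l+z_l)g\in J_U(a')$. Since $q(\sum_lm_l^2)q\geq\eps^2q^2/(4N)$, we get $q\in J_U(a')$. Letting $\eps\to0$, regularity gives $q\in J_U(a)$. This contradicts $\pi(q)\neq0$.
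\end{proof}

\begin{lemma}\label{lem:spread}
Let $(a,b)$ be regular and let $U$ be a bounded rational interval. If there is an $L$-frame in $U$ over $e$, then $\overline{\operatorname{span}}\,AeA\subseteq R_U(a,b)$.
\end{lemma}

\begin{proof}
Let $v$ be the frame, with $f(a)v=v$, and let $x\in Ae$. Apply Proposition~\ref{prop:cyclic} to $y=bv$ to obtain $a_n$ and $y_n$. Put
\[
v^{(n)}=f(a_n)v,\qquad S_n=v^{(n)*}v^{(n)}+1-v^*v,\qquad\Delta_n=y_n-bv^{(n)}.
\]
Then $v^{(n)}\to v$, $S_n\to1$ in $M_L(A)$, and $\Delta_n\to0$. For large $n$ define
\[
b_n=b+\Delta_nS_n^{-1}v^{(n)*}+v^{(n)}S_n^{-1}\Delta_n^*,
\]
so that $(a_n,b_n)\to(a,b)$ in $\Omega$. If $\eta$ is a column over $\overline{eA}$, then $v^*v\eta=\eta$, and so $v^{(n)*}v^{(n)}\eta=S_n\eta$. Consequently
\[
y_n\eta=b_nv^{(n)}\eta-v^{(n)}S_n^{-1}\Delta_n^*v^{(n)}\eta\in R_U(a_n,b_n).
\]
Thus $\KK(a_n,y_n)\subseteq R_U(a_n,b_n)$, and regularity gives $x\in R_U(a,b)$. This suffices, because $R_U(a,b)$ is a closed right ideal.
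\end{proof}

\subsection{Commutants}\label{sub:comm}

\begin{prop}\label{prop:comm}
Let $(a,b)\in\Omega$. Suppose that we are given finitely many bounded open intervals $U_r$ with disjoint closures, and a model for each $r$. Then there is a sequence $(a_n,b_n)\to(a,b)$ in $\Omega$ with the following property. Let $T\in B(\HH)_\infty$ be represented by operators $T_n$ commuting with $a_n$ and $b_n$, and let $g,h$ be covered by the $r$-th model. Then $gTh$ commutes with $f(a)xf'(a)$ for all $x\in A$ and $f,f'\in C_0(U_r)$.
\end{prop}

\begin{proof}
Choose bounded open intervals $V_r\supseteq\overline{U_r}$ with disjoint closures. We omit the index $r$ when only one model is involved.

\smallskip\noindent\emph{Step 1: projections in the model.}
Put $H=\psi(1)$. Let $\gamma$ be a cutoff with $\gamma(0)=0$ and $\gamma=1$ on $[\frac1{10},1]$. Write $\hat x=\gamma(\psi)(x)$, which commutes with $H$, and put $\alpha=\hat a$ and $\beta=\hat b$. If $Y\in F_\infty$ satisfies $\gamma(H)Y=Y$, then \eqref{eq:model} gives
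\begin{equation}\label{eq:act}
x\rho(Y)=\rho(\hat xY),\qquad f(a)\rho(Y)=\rho(f(\alpha)Y)
\end{equation}
for $x\in A$ and continuous $f$. The second identity follows by iterating the first.

By (F4), lift $H$ and $\alpha$ to commuting self-adjoint $H_n$ and $\alpha_n$. Define
\[
E_n=1_{\overline U}(\alpha_n),\qquad
Q_n=1_{[1/5,\infty)}(H_n)1_V(\alpha_n),\qquad
P^0_n=1_{[4/5,\infty)}(H_n)E_n,
\]
and denote their classes in $F_\infty$ by $E$, $Q$ and $P^0$. The elements $EH$ and $E\beta E$ commute. Using (F4) again, lift them to commuting self-adjoint elements of $\prod E_nF_nE_n$. Take the spectral projection of the $n$-th lift of $EH$ for $[\frac12,\infty)$, and multiply it by the central support of $P_n^0$ in $F_n$. Let $P$ be the class of the resulting sequence. Then
\[
P^0\leq P\leq EQ,\qquad E\beta P=P\beta P,\qquad\gamma'(H)P=P,
\]
where $\gamma'$ is a cutoff equal to $0$ on $[0,\frac3{10}]$ and to $1$ on $[\frac25,1]$. Choose new projections $P_n$ lifting $P$, with $P_n^0\leq P_n\leq E_nQ_n$ and with the same central support as $P_n^0$.

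Since $\beta P=\gamma'(H)\beta P$, we have
\begin{equation}\label{eq:inQ}
Qf(\alpha)\beta P=f(\alpha)\beta P\qquad(f\in C_0(V)).
\end{equation}
If the model covers $h$, then $h=\rho(\gamma''(H))h$ for a cutoff $\gamma''$ vanishing on $[0,\frac9{10}]$ with $\gamma''(1)=1$. For $f\in C_0(U)$ the projection $P^0$ acts as a unit on $f(\alpha)\gamma''(H)$. So \eqref{eq:act} gives
\begin{equation}\label{eq:cover}
\rho(P)f(a)h=f(a)h\qquad(f\in C_0(U)).
\end{equation}

\smallskip\noindent\emph{Step 2: general position.}
Change $\alpha_n$ by $o(1)$ inside $P_n^0F_nP_n^0$, so that $\alpha_nP_n^0$ becomes a combination of orthogonal minimal projections summing to $P_n^0$. We take the coefficients to be distinct points of $U$ which are not eigenvalues of $\alpha_n(1-P_n^0)$. Let $\mathcal P_n$ be this set of minimal projections. Its members are spectral projections of $\alpha_n$. The new $\alpha_n$ still commutes with $Q_n$ and satisfies $1_{\overline U}(\alpha_n)=E_n$.

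Lift $P\beta P$ to self-adjoint $\beta_n\in P_nF_nP_n$. After a change of size $o(1)$, the spectral projections of $\beta_n$ in $P_nF_nP_n$ are minimal, and none is orthogonal to a member of $\mathcal P_n$ in the same simple summand. Every simple summand of $P_nF_nP_n$ contains a member of $\mathcal P_n$. Hence $P_n$, $\beta_n$ and $\mathcal P_n$ generate $P_nF_nP_n$.

\smallskip\noindent\emph{Step 3: the perturbation.}
Choose cutoffs $k_r$ with disjoint supports and $k_r=1$ on $V_r$. By \eqref{eq:act}, $k_r(a)\rho_r(Q_r)=\rho_r(Q_r)$. Restrict $\varphi_{r,n}$ to the corner given by $Q_{r,n}$, and apply Lemma~\ref{lem:move}. We may then assume that these restrictions have orthogonal ranges in $I$ for distinct $r$. This does not change $\rho_r$ on the corner given by $Q_r$.

Apply Lemma~\ref{lem:interp} with
\[
e=\sum_r\varphi_{r,n}(Q_{r,n}),\qquad\Delta=\sum_r\varphi_{r,n}(\alpha_{r,n}Q_{r,n})-a.
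\]
By \eqref{eq:act}, $\norm{\Delta1_{\{1\}}(e)}\to0$. We obtain $a_n\to a$ in $a+I_\sa$ such that, for every model,
\begin{equation}\label{eq:exacta}
a_n\rho_n(Q_n)=\rho_n(\alpha_nQ_n).
\end{equation}
In particular $\rho_n(P_n)\leq\Pi_n$, where $\Pi_n=1_{\overline U}(a_n)$.

Fix a cutoff $f\in C_0(V)$ equal to $1$ near $\overline U$. Choose cutoffs $f_n$ with $f_nf=f_n$ which equal $1$ on $\overline U$ and vanish at the eigenvalues of $\alpha_n$ outside $\overline U$. Let $\Gamma\in A_\infty$ be the class of $(f_n(a_n))_n$. Then $\Gamma=\Gamma f(a)$, and $\Gamma\rho(Q)=\rho(EQ)$ by \eqref{eq:exacta}. With \eqref{eq:act} and \eqref{eq:inQ} this gives
\begin{equation}\label{eq:approxb}
\Gamma b\rho(P)=\Gamma\rho(f(\alpha)\beta P)=\rho(E\beta P)=\rho(P\beta P).
\end{equation}
Apply Lemma~\ref{lem:interp} again, now with
\[
e=\sum_r\varphi_{r,n}(P_{r,n}),\qquad
\Delta=\sum_r\big(\varphi_{r,n}(\beta_{r,n})-f_{r,n}(a_n)\,b\,f_{r,n}(a_n)\big).
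\]
For each model, $\Delta\rho_n(P_n)=\rho_n(\beta_n)-f_n(a_n)b\rho_n(P_n)$, and this tends to $0$ by \eqref{eq:approxb}. We obtain $b_n\to b$ in $b+I_\sa$ with $b_n\rho_n(P_n)=(b+\Delta)\rho_n(P_n)$. Since $\Pi_nf_n(a_n)=\Pi_n$, it follows that
\begin{equation}\label{eq:exactb}
\Pi_nb_n\Pi_n\,\rho_n(P_n)=\rho_n(\beta_n).
\end{equation}

\smallskip\noindent\emph{Step 4: the commutant.}
Let $T_n$ commute with $a_n$ and $b_n$. By \eqref{eq:exacta}, the compression of $T_n$ to $\rho_n(Q_n)$ commutes with $\rho_n(\alpha_nQ_n)$, and hence with $\rho_n(\mathcal P_n)$. So $T_n'=\rho_n(P_n)T_n\rho_n(P_n)$ commutes with $\rho_n(\mathcal P_n)$. As $T_n$ commutes with $\Pi_nb_n\Pi_n$, equation \eqref{eq:exactb} shows that $T'_n$ also commutes with $\rho_n(\beta_n)$. By Step~2, $T'=\rho(P)T\rho(P)$ commutes with $\rho(PF_\infty P)$.

By density it suffices to show that $gTh$ commutes with each $x\in A$ satisfying $f(a)x=x=xf(a)$ for some cutoff $f\in C_c(U)$. Put $g'=f(a)g$ and $h'=f(a)h$. These positive elements commute with $x$, and by \eqref{eq:cover} they lie under $\rho(P)$. Also $\rho(P)x\rho(P)=\rho(P\hat xP)$ by \eqref{eq:act}, and $T$ commutes with $f(a)$. Therefore
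\begin{align*}
gTh\,x=g'Txh'&=g'T'\rho(P\hat xP)h'\\
&=g'\rho(P\hat xP)T'h'=g'xTh'=x\,gTh.\qedhere
\end{align*}
\end{proof}

\subsection{Representations of large dimension}\label{sub:large}

\begin{prop}\label{prop:large}
Let $k\geq1$ and $I=I_k(A)$. Put $m=\max\{k+1,N(N+1)\}$ and $k'=NmL$. If $(a,b)\in\Omega$ is regular, then $I_{k'}(A)\subseteq\Cstar(1,a,b)$.
\end{prop}

\begin{proof}
Write $B=\Cstar(1,a,b)$, and let $\pi$ be an irreducible representation of $A$ of dimension greater than $k'$, possibly infinite. We will find an ideal $J$ of $A$ with $J\subseteq B$ and $\pi(J)\neq0$. This suffices. Indeed, the largest ideal of $A$ contained in $B$ is then annihilated only by irreducible representations of dimension at most $k'$, so it contains $I_{k'}(A)$.

Since $k'>k$, we have $\pi(I)\neq0$. By Lemma~\ref{lem:spectrum}, the spectrum of $\pi(a)$ has at least $mL$ points. Choose bounded rational intervals $U_1,\dots,U_m$ with disjoint closures, each containing at least $L$ of them. Lemma~\ref{lem:frame} gives an $L$-frame in $U_r$ over some $e_r$ with $\pi(e_r)\neq0$. Let $J$ be the intersection of the closed ideals generated by $e_1,\dots,e_m$. Then $\pi(J)\neq0$ because $\ker\pi$ is prime, and Lemma~\ref{lem:spread} gives
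\begin{equation}\label{eq:JinR}
J\subseteq R_{U_r}(a,b)\qquad(r=1,\dots,m).
\end{equation}

Let $B_r$ be the closed ideal of $B$ generated by $\{f(a):f\in C_0(U_r)\}$. By \eqref{eq:JinR}, $J$ is the closed span of $B_rJ$ for each $r$, and hence of $B_1\cdots B_mJ$. A representation of dimension at most $k<m$ annihilates some $B_r$, so $B_1\cdots B_m\subseteq I$. Thus
\begin{equation}\label{eq:nondeg}
J=\overline{\operatorname{span}}\,(B\cap I)J.
\end{equation}

Fix $x\in J$ and $\eps>0$. Take pairs $(g_r,h_r)$ and models from Proposition~\ref{prop:pairs}, assign the $r$-th model to $U_r$, and let $(a_n,b_n)$ be given by Proposition~\ref{prop:comm}. Put $D_n=\Cstar(1,a_n,b_n)$. By the Hahn--Banach theorem there are $\xi_n,\eta_n$ in the unit ball of $\HH$ with $\eta_n\perp D_n\xi_n$ and $\langle x\xi_n,\eta_n\rangle=\dist(x,D_n)$. The projection $T_n$ onto $\overline{D_n\xi_n}$ commutes with $D_n$ and satisfies $\norm{[T_n,x]}\geq\dist(x,D_n)$. Its class $T$ commutes with $B$, and by regularity
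\[
\dist(x,B)\leq\norm{[T,x]}.
\]

Each $g_rTh_r$ commutes with $B$. By Proposition~\ref{prop:comm} it therefore commutes with every product $yy'^*$ with $y,y'\in R_{U_r}(a,b)$. By \eqref{eq:JinR} it commutes with $J$. Hence $\norm{[uTu,x]}\leq2\eps\norm x$.

For $w\in B\cap I$ we have $uTuw=uTw=uwT=wT=Tw$. By \eqref{eq:nondeg} the self-adjoint element $T-uTu$ annihilates $J$, so $[T,x]=[uTu,x]$. We conclude that $\dist(x,B)\leq2\eps\norm x$. As $\eps$ was arbitrary, $J\subseteq B$.
\end{proof}

\subsection{Representations of bounded dimension}\label{sub:end}

We no longer assume that $A$ is unital.

\begin{proof}[Proof of Theorem~\ref{thmB}]
Write $I_j=I_j(A)$, and let $\Omega^{(n)}$ be the space of self-adjoint lifts of the given tuple. Adjoining a unit changes neither the ideals $I_j$ nor finiteness of the nuclear dimension. Apply Proposition~\ref{prop:large} to the first two coordinates. It gives $k'$ such that, for generic $\mathbf a\in\Omega^{(n)}$, we have $I_{k'}\subseteq\Cstar(\mathbf a)+\C1$. Then $I_{k'}\cap\Cstar(\mathbf a)$ is an ideal of codimension at most one in $I_{k'}$. Since $I_{k'}$ has no characters, $I_{k'}\subseteq\Cstar(\mathbf a)$.

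It remains to show that a generic $\mathbf a$ generates $A/I_{k'}$. Let $k<j\leq k'$, and let $Y$ be a nonempty compact subset of $X_j(A)$, which is the spectrum of $I_{j-1}/I_j$. The corresponding quotient $D_Y$ of $I_{j-1}$ is unital and $j$-homogeneous with spectrum $Y$, so the quotient map extends to $A$. Since $I_{j-1}\subseteq I_k$, the induced map $\Omega^{(n)}\to(D_Y)_\sa^n$ is a continuous open surjection. By \eqref{eq:hyp} and (F5), $\gr(D_Y)\leq n-1$, so the generating $n$-tuples of $D_Y$ form a dense $G_\delta$ set. Hence a generic $\mathbf a$ generates $D_Y$.

Exhaust each $X_j(A)$ by an increasing sequence of compact sets. It follows that, for generic $\mathbf a$, the irreducible representations of each dimension $j\in(k,k']$ stay irreducible and pairwise inequivalent on $\Cstar(\mathbf a)$. The same holds in dimensions at most $k$, because $\mathbf a$ generates $A/I_k$. By (F6), $\mathbf a$ generates $A/I_{k'}$.
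\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Single generation passes to quotients. Conversely, for $j>k$ we have $\dim X_j(A)\leq d<2k\leq2(j-1)$ by (F1). So Theorem~\ref{thmB} applies with $n=2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corC}]
For (i) we have $k=1$ and $A/I_1(A)=C_0(X_1)$. By the Stone--Weierstrass theorem, this algebra is singly generated exactly when $X_1\cup\{0\}$ embeds in the plane. In (ii) the quotient is zero, so every self-adjoint pair lifts a generating pair, and Theorem~\ref{thmB} applies.

For (iii) we may assume that $A$ is unital, since adding a point to $X_1$ does not change the right-hand side. Call that number $n-1$; it is finite by (F1). Density of generating tuples passes to quotients, and $A$ is not commutative, so (F5) gives $\gr(A)\geq n-1$. Conversely, let $k=\lfloor d/2\rfloor+1$. By (F5), generating $n$-tuples are dense in $A/I_k(A)$. Their lifts are dense in $A_\sa^n$, and by Theorem~\ref{thmB} each lift is a limit of generating tuples.
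\end{proof}

\begin{remark}\label{rem:sharp}
The bound in Theorem~\ref{thmA} is optimal for every $d\geq1$. For $d=1$ take $C(X)$ with $X$ a nonplanar graph. For $d=2m\geq2$, let $\mathcal L$ be the tautological line bundle over $\C P^m$, let $V=\C\oplus\mathcal L^{\oplus m}$, and let $A$ be the algebra of sections of $\operatorname{End}V$. It has nuclear dimension $2m$, and $A/I_m(A)=0$. We check that no self-adjoint pair $a,b$ generates every fibre.

If $m=1$, the traceless parts of such a pair would be pointwise independent sections of the real bundle $\R\oplus\mathcal L$. This is impossible, as its second Stiefel--Whitney class is nonzero. If $m\geq2$, then $a$ and $b$ would define two sections without a common zero of the bundle $\operatorname{Hom}(\ell,\ell^\perp)$ over the projectivization of $V$. The cohomology ring of the projectivization is $\mathbb Z[x,y]/(x^{m+1},y(x-y)^m)$, where $x=c_1(\mathcal L)$ and $y=c_1(\ell)$. The Euler class of the bundle is $(x-y)^{m-1}(x-(m+1)y)$. Its square is $\pm x^my^m\neq0$, a contradiction. For $d=2m+1$ use $C([0,1],A)$.
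\end{remark}

\begin{remark}\label{rem:graph}
Let $E$ be a countable directed graph. Then $\Cstar(E)$ has finite nuclear dimension \cite{EFS}. A finite-dimensional representation annihilates all but finitely many vertex projections. By the description of gauge-invariant ideals in \cite{BHRS}, only countably many of them contain all but finitely many vertex projections. So $X_j(\Cstar(E))$ is a countable union of gauge orbits, and has dimension at most one. Theorem~\ref{thmB} therefore applies with $n=2$ and $k=1$.

A character is nonzero on exactly one vertex projection $p_{v_i}$, and on at most one edge, which must be one of the loops $e_{i,1},e_{i,2},\dots$ at $v_i$. Thus $\sum_i4^{-i}\big(p_{v_i}+\sum_j4^{-j}s_{e_{i,j}}\big)$ generates the abelianization. A generic perturbation of this element by the commutator ideal generates $\Cstar(E)$, which recovers the theorem of \cite{CGW}.
\end{remark}

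\begin{remark}\label{rem:nil}
Let $G$ be an infinite finitely generated nilpotent group, and let $r\geq1$ be the rank of its abelianization. Then $\Cstar(G)$ has finite nuclear dimension \cite{EM}. In each finite dimension, $G$ has only finitely many irreducible representations up to twisting by characters \cite[Theorem~6.6]{LM}, so $\dim X_j(\Cstar(G))\leq r$. The character space is a finite disjoint union of $r$-tori, which embeds in $\R^{r+1}\setminus\{0\}$ but not in $\R^r$. Theorem~\ref{thmB}, with $n=r+1$ and $k=1$, shows that the least number of self-adjoint generators of $\Cstar(G)$ is exactly $r+1$.
\end{remark}

\end{document}
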